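# Nested Markov equivalence for acyclic directed mixed graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nested Markov model of an acyclic directed mixed graph (ADMG) is defined by conditional independences and by their generalizations, such as the Verma constraint. Different graphs may define the same model. We determine exactly when this happens, for all ADMGs and all nontrivial state spaces. Every ADMG can be brought to a reduced form in polynomial time. Two ADMGs are equivalent if and only if their reduced forms have the same bidirected edges and Markov equivalent directed parts, and agree on each edge whose endpoints have different siblings. We also show that one type of edge mark change connects all equivalent maximal arid graphs, and we identify the marks common to an equivalence class. Finally, we prove that the Gaussian distributions in a nested Markov model determine the whole model.

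*Keywords:* graphical models, hidden variable models, Markov equivalence, Verma constraint, causal discovery.

## 1. Introduction

A graphical model is a set of distributions, and observational data can at best identify this set. To learn a graph from such data, one therefore needs to know which graphs define the same set. For directed acyclic graphs (DAGs) the answer is classical: two DAGs are Markov equivalent if and only if they have the same adjacencies and unshielded colliders (Verma and Pearl, 1990).

Hidden variables produce constraints other than conditional independences. Consider the following graphs.

| Graph | Directed edges | Bidirected edges |
|---|---|---|
| $\mathcal G_1$ | $1\to2\to3\to4$, $1\to3$ | $2\leftrightarrow4$ |
| $\mathcal G_2$ | $4\to2\to3\to1$, $4\to3$ | $2\leftrightarrow1$ |
| $\mathcal G_3$ | $1\to3\to4$, $1\to2$, $3\to2$, $4\to2$ | none |

The DAG $\mathcal G_3$ states that $X_1$ and $X_4$ are independent given $X_3$. The graph $\mathcal G_1$ implies no conditional independence, but requires that

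$$\sum_{x_2}p(x_4\mid x_1,x_2,x_3)\,p(x_2\mid x_1)$$

be free of $x_1$ (Robins, 1986; Verma and Pearl, 1990). The graph $\mathcal G_2$ imposes this constraint with $1$ and $4$ exchanged.

Richardson, Evans, Robins and Shpitser (2023), hereafter RERS, introduced the *nested Markov model* of an ADMG to describe all constraints of this kind. They characterized it by Markov properties and a factorization, and proved that it contains the margins of the corresponding hidden variable DAG models. Their Theorem 39 identifies the graphs whose model is saturated, which is one equivalence class. In their Section 1.1 they leave the general theory of equivalence open.

For ordinary conditional independence models, that theory is well developed. Equivalence of maximal ancestral graphs has been characterized through colliders (Ali, Richardson and Spirtes, 2009), mark changes (Zhang and Spirtes, 2005; Tian, 2005) and parameterizing sets (Hu and Evans, 2020).

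Less is known in the nested case. Shpitser et al. (2012, 2014) studied the classes on four vertices. Shpitser, Evans and Richardson (2018) showed that every ADMG is equivalent to a *maximal arid graph*, but a class may contain many of these. Van Ommen (2024) showed that equivalent maximal arid graphs have algebraically equivalent linear models, and gave a randomized test of this necessary condition. Parameterizing sets no longer suffice: the three graphs above have the same ones and define different models.

In this paper we give a necessary and sufficient graphical condition for nested Markov equivalence, and we prove that van Ommen's necessary condition is also sufficient.

### 1.1. Applications of the characterization

Our condition can be checked by a deterministic algorithm in polynomial time. A score-based search can thus recognize a model it has already visited, and can traverse a class by local moves. We also obtain the edge marks shared by all maximal arid graphs in a class. These play the role that the partial ancestral graph plays for conditional independence models (Zhang, 2008).

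For discrete variables, the nested Markov model captures every equality constraint of a hidden variable DAG model (Evans, 2018). Our condition therefore also decides whether two such DAGs impose the same equality constraints.

### 1.2. Overview of the argument

We first replace bidirected edges by directed ones for as long as a local condition allows. We then show that two equivalent graphs obtained in this way differ only by edge reversals. This plan, including the use of a representative with as few bidirected edges as possible, is that of Zhang and Spirtes (2005) for ancestral graphs.

Their proof rests on m-separation, which does not detect nested constraints. We use a different invariant, called *concordance*. It consists of the parameterizing sets together with information about the curvature of the model at an independence distribution. The main step is to show that this invariant detects every bidirected edge that cannot be removed.

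Section 2 introduces the model and the graphical concepts. Section 3 gives the characterization, as Theorem 8. Section 4 treats linear models and invariant marks. All proofs are in the Appendices.

## 2. Nested Markov models

### 2.1. Basic concepts

An ADMG $\mathcal G$ has a finite vertex set $V$, directed and bidirected edges, and no directed cycles. Vertices joined by $\leftrightarrow$ are *siblings*. The *directed part* of $\mathcal G$ is the DAG formed by its directed edges. We fix a topological ordering of each graph, to which the word *last* refers. We abbreviate $\{a,b\}$, $C\cup\{a\}$ and $C\setminus\{a\}$ to $ab$, $Ca$ and $C-a$.

For $R\subseteq V$, let $\operatorname{pa}(R)$ and $\operatorname{sib}(R)$ be the unions of the parent sets and sibling sets of its vertices. Both may intersect $R$. Put

$$\operatorname{fam}(R)=R\cup\operatorname{pa}(R),\qquad \operatorname{st}(R)=R\setminus\operatorname{pa}(R).$$

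Vertices in $\operatorname{st}(R)$ are *sterile* in $R$. A nonempty set is *connected* if any two of its vertices are joined by a bidirected path within it. The *districts* of $R$ are its maximal connected subsets.

The *intrinsic sets* form the smallest family that contains the districts of $V$ and, with each member $S$, the districts of $S-h$ for every $h\in\operatorname{st}(S)$. A set is *closed* if all its districts are intrinsic. Deleting a sterile vertex or a district from a closed set leaves a closed set.

### 2.2. Kernels

Each $X_v$ takes values in a $\sigma$-finite measure space $(\mathfrak X_v,\mu_v)$. We assume this space is *nontrivial*, meaning that it can be split into two sets of positive measure. Since the fixing operation of RERS divides by conditional densities, we work with strictly positive densities. Identities between densities hold almost everywhere.

Let $\mathcal P^{\mathrm n}(\mathcal G)$ be the set of positive densities that are nested Markov with respect to $\mathcal G$. We use the following restatement of the factorization of RERS, which is close to the recursive definition of Evans and Richardson (2019).

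**Proposition 1.** *A positive density $p$ lies in $\mathcal P^{\mathrm n}(\mathcal G)$ if and only if there are positive functions $q_S(x_{\operatorname{fam}(S)})$, one for each intrinsic set $S$, such that*

$$p=q_V,\qquad \int q_S\,d\mu_h=q_{S-h}\quad\text{for all }h\in\operatorname{st}(S).\tag{1}$$

*Here, for closed $R$, $q_R$ is the product of $q_D$ over the districts $D$ of $R$, and $q_\emptyset=1$.*

We call such a family a *kernel system* for $p$. The second identity in (1) extends at once to all closed sets.

### 2.3. Parameterizing sets

**Definition 2.** A *witness* for a nonempty set $A$ is a connected set $E$ with
$$\operatorname{st}(E)\subseteq A\subseteq\operatorname{fam}(E).$$
The set $A$ is *parameterizing* if it has a witness, and *constrained* otherwise. For parameterizing $A$, let $S(A)$ be the union of its witnesses, and let $H(A)=\operatorname{st}(S(A))$ be its *head*.

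These are the parameterizing and constrained sets of Evans (2018). When a second graph $\mathcal G'$ is present, $S'$ and $H'$ refer to it.

**Lemma 3.** *Let $A$ and $B$ be parameterizing.*

*(i) Every witness for $A$ contains the last vertex of $A$. The set $S(A)$ is a witness for $A$, and is the only intrinsic one.*

*(ii) If $H(B)\subseteq\operatorname{fam}(S(A))$ and $S(B)$ meets $S(A)$, then $S(B)\subseteq S(A)$. Every set between $H(A)$ and $\operatorname{fam}(S(A))$ is parameterizing, with largest witness $S(A)$.*

*(iii) If $A-u$ is constrained, then $u\in H(A)$.*

### 2.4. Maximal arid graphs

An ADMG is *arid* if every connected set with more than one vertex has at least two sterile vertices. It is *maximal* if every nonadjacent pair is constrained. A maximal arid graph is called a *MArG*.

In a MArG, an edge $a\to b$ gives $S(ab)=\{b\}$, and an edge $a\leftrightarrow b$ gives $H(ab)=ab$. Hence each pair is joined by at most one edge. Moreover, a pair having a witness with more than one vertex is joined by a bidirected edge.

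For any ADMG $\mathcal G$, let $\mathcal G^\dagger$ have the edge $a\to b$ when $H(ab)=\{b\}$, the edge $a\leftrightarrow b$ when $H(ab)=ab$, and no edge when $ab$ is constrained. The next result is due to Shpitser, Evans and Richardson (2018). We include a short proof in the present notation.

**Proposition 4.** *The graph $\mathcal G^\dagger$ is a MArG, and $\mathcal P^{\mathrm n}(\mathcal G^\dagger)=\mathcal P^{\mathrm n}(\mathcal G)$.*

## 3. Nested Markov equivalence

### 3.1. Covered mark changes

**Definition 5.** Let $\mathcal G_\leftrightarrow$ and $\mathcal G_\to$ be mixed graphs that agree, except that the only edge between $a$ and $b$ is $a\leftrightarrow b$ in the first and $a\to b$ in the second. They differ by a *covered mark change* if there is a set $Z\subseteq V-b$ containing $a$ such that, in $\mathcal G_\leftrightarrow$,

$$(Z-a)\cup\operatorname{pa}(Z)\subseteq\operatorname{pa}(b),\qquad \operatorname{sib}(Z)\subseteq Z\cup\operatorname{sib}(b)\cup\{b\}.\tag{2}$$

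In words, $b$ inherits the parents and outside siblings of $Z$, and all of $Z$ except $a$ points to $b$. In a MArG, any set satisfying (2) contains the district of $a$ in $\operatorname{pa}(b)\cup\{a\}$, and this district then satisfies (2) itself. So only one set needs to be tested.

**Proposition 6.** *If two graphs differ by a covered mark change and one is a MArG, then so is the other, and they have the same nested Markov model.*

A MArG is *reduced* if none of its bidirected edges can be made directed by a covered mark change. A *reduced form* of an ADMG $\mathcal G$ is obtained from $\mathcal G^\dagger$ by making such changes, in any order, until none is possible.

### 3.2. Concordance

Suppose that

$$u\in B\subseteq A,\qquad A\text{ and }B\text{ are parameterizing},\qquad A-u\text{ is constrained}.\tag{3}$$

By Lemma 3(iii), $u$ is sterile in $S(A)$. By Lemma 3(ii), exactly one of the following holds:

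- $B$ is *attached*: $S(B)\subseteq S(A)$ and $u\in H(B)$;
- $B$ is *detached*: $S(B)\cap S(A)=\emptyset$, so $u\notin S(B)$.

**Definition 7.** Two ADMGs on $V$ are *concordant* if they have the same parameterizing sets and, whenever (3) holds, $u\in H(B)$ if and only if $u\in H'(B)$.

Concordance is an equivalence relation.

### 3.3. Characterization of equivalence

**Theorem 8.** *Let $\mathcal G$ and $\mathcal G'$ be ADMGs on $V$, and choose any reduced form of each. For any nontrivial state spaces, the following are equivalent.*

*(i) $\mathcal P^{\mathrm n}(\mathcal G)=\mathcal P^{\mathrm n}(\mathcal G')$.*

*(ii) $\mathcal G$ and $\mathcal G'$ are concordant.*

*(iii) The two reduced forms satisfy all of the following:*

- *(a) they have the same bidirected edges;*
- *(b) their directed parts are Markov equivalent DAGs;*
- *(c) if $a\to b$ in one and $b\to a$ in the other, then $\operatorname{sib}(a)=\operatorname{sib}(b)$.*

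*(iv) $\mathcal G^\dagger$ and $\mathcal G'^\dagger$ are joined by a sequence of MArGs in which consecutive graphs differ by a covered mark change.*

*These conditions can be decided in $O(|V|^6)$ time.*

In particular, equivalence does not depend on the state spaces. We call graphs satisfying these conditions *nested Markov equivalent*.

**Example 9.** Each of $\mathcal G_1,\mathcal G_2,\mathcal G_3$ has the constrained sets $\{1,4\}$ and $\{1,3,4\}$ and no others. All three are reduced and their bidirected edges differ, so no two are equivalent.

Now replace either $1\to2$ or $1\to3$ in $\mathcal G_1$ by a bidirected edge. Each change is covered, with $Z=\{1\}$, and so preserves the model. If both are made, then $\{1,4\}$ acquires the witness $V$ and the model changes.

## 4. Connections with causal inference

### 4.1. Linear structural equation models

Let $\mathcal L(\mathcal G)$ be the set of covariance matrices $(I-\Lambda)^{-1}\Omega(I-\Lambda)^{-\mathsf T}$. Here $\Lambda_{vw}=0$ unless $w\to v$, and $\Omega$ is positive definite with $\Omega_{vw}=0$ unless $v=w$ or $v\leftrightarrow w$. Two graphs are *algebraically equivalent* if these sets have the same Zariski closure.

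Let $\mathcal N(\mathcal G)$ be the set of positive definite matrices whose centered Gaussian density lies in $\mathcal P^{\mathrm n}(\mathcal G)$. Shpitser, Evans and Richardson (2018, Theorem 35) proved that $\mathcal N(\mathcal G)=\mathcal L(\mathcal G^\dagger)$.

**Theorem 10.** *Algebraically equivalent ADMGs are nested Markov equivalent. Consequently, for any two ADMGs on $V$, the following are equivalent:*

*(i) $\mathcal G$ and $\mathcal G'$ are nested Markov equivalent;*

*(ii) $\mathcal N(\mathcal G)=\mathcal N(\mathcal G')$;*

*(iii) $\mathcal G^\dagger$ and $\mathcal G'^\dagger$ are algebraically equivalent.*

Thus Theorem 8 also characterizes equivalence of linear Gaussian models on MArGs.

### 4.2. Invariant edge marks

Call an edge $a\to b$ of a MArG *loose* if some set $Z\ni a$ satisfies

$$Z\cup\operatorname{pa}(Z)\subseteq\operatorname{pa}(b),\qquad \operatorname{sib}(Z)\subseteq Z\cup\operatorname{sib}(b).\tag{4}$$

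**Theorem 11.** *Let $\mathcal C$ be a nested Markov equivalence class of MArGs.*

*(i) An arrowhead occurs in every member of $\mathcal C$ if and only if it occurs in every reduced member.*

*(ii) An edge $a\to b$ occurs in every member of $\mathcal C$ if and only if it occurs in every reduced member and is loose in none of them.*

*All these marks can be computed from one member in polynomial time.*

For example, $\mathcal G_1$ is the only reduced graph in its class, and its loose edges are $1\to2$ and $1\to3$. The Verma constraint therefore determines the edges $2\to3$, $3\to4$ and $2\leftrightarrow4$, together with the arrowheads at $2$ and $3$ on the remaining two edges.

## 5. Summary

We have characterized nested Markov equivalence of arbitrary ADMGs in three ways: by an invariant, by a polynomial-time graphical criterion, and by local transformations. Both the binary and the Gaussian distributions in a model determine its equivalence class. Our results concern equality of nested models. We do not characterize inclusion of one model in another, nor equivalence of hidden variable models once inequality constraints are taken into account.

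## Appendix A. Results on kernels and parameterizing sets

**Proof of Proposition 1.** Let $p$ be nested Markov. Every intrinsic set $S$ is reachable, since a sterile vertex is fixable and a district can be fixed in reverse topological order. Let $q_S$ be the kernel obtained by fixing $V\setminus S$. By RERS, it does not depend on the fixing sequence (Theorem 31) and is a function of $x_{\operatorname{fam}(S)}$ (Corollary 32). Kernels of reachable sets factorize over districts (Theorem 35), and fixing a childless vertex is marginalization (Proposition 20). This gives (1).

Conversely, take a kernel system. We show by induction that each valid fixing sequence leaves a closed set $R$ and yields $q_R$. This is the nested factorization.

Let $r$ be fixable in $R$, with district $D$. Then $r$ has no proper descendant, within $R$, that lies in $D$. In particular $r$ is sterile in $D$, so $R-r$ is closed. Integrate out the proper descendants of $r$ within $R$, in reverse topological order. By (1), the conditional density of $x_r$ given all remaining variables is $q_D/q_{D-r}$. This involves only $r$ and its Markov blanket $\operatorname{fam}(D)-r$, so it is the divisor used in fixing $r$. The result of fixing is $q_{R-r}$. ∎

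We record two operations that can be applied to any positive kernel $Q_R$ over $x_R$ given $x_{V\setminus R}$:

$$Q_{R-h}=\int Q_R\,d\mu_h,\qquad Q_D=\prod_{w\in D}Q_R\big(x_w\mid x_{\{y\in R:\ y\text{ precedes }w\}},\,x_{V\setminus R}\big).\tag{5}$$

Suppose that $Q_R=q_R$ belongs to a kernel system, that $h$ is sterile in $R$, and that $D$ is a district of $R$. Then (5) returns $q_{R-h}$ and $q_D$. For the latter, apply (1) to the initial segments of $R$; the product telescopes.

**Lemma A.1.** *Let $R$ be $V$, an intrinsic set, or $S-h$ with $S$ intrinsic and $h\in\operatorname{st}(S)$. If $E$ is connected and $\operatorname{st}(E)\subseteq R$, then $E\subseteq R$.*

*Proof.* The property holds for $V$. It passes to districts because $E$ is connected. It passes from $S$ to $S-h$ because, if $h\in E\subseteq S$, then $h\in\operatorname{st}(E)$. ∎

**Proof of Lemma 3.** (i) If $E$ is a witness for $A$, every vertex of $\operatorname{pa}(E)$ is a proper ancestor of a vertex of $\operatorname{st}(E)\subseteq A$. So the last vertex $v$ of $A$ lies in $E$. It follows that a union of witnesses is connected, and hence is a witness.

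For any nonempty $A$ with last vertex $v$, define *peeling for $A$* as follows. Start with $R=V$, and repeat these steps while one applies:

1. If $R$ has a sterile vertex outside $A$, delete it.
2. Otherwise, if $R$ is not connected, replace it by the district containing $v$.

Whenever $\operatorname{st}(R)\subseteq A$, the vertex $v$ is last in $R$, and so is sterile in $R$. The set $R$ stays closed and contains every witness for $A$. It ends as an intrinsic set with $\operatorname{st}(R)\subseteq A$. So $A$ is parameterizing exactly when $A\subseteq\operatorname{fam}(R)$ at the end, and then $R=S(A)$.

Finally, an intrinsic witness for $A$ contains $H(A)$, because the vertices of $H(A)$ lie in $A$ and have no child in $S(A)$. It therefore contains $S(A)$, by Lemma A.1.

(ii) For the first claim, $S(A)\cup S(B)$ is a witness for $A$. The second follows from (i).

(iii) Otherwise $S(A)$ would be a witness for $A-u$. ∎

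## Appendix B. Equal models are concordant

**Lemma B.1.** *If $\mathcal P^{\mathrm n}(\mathcal G)=\mathcal P^{\mathrm n}(\mathcal G')$, then $\mathcal G$ and $\mathcal G'$ are concordant.*

*Proof.* Replacing each $\mu_v$ by an equivalent measure preserves the existence of a kernel system. We may therefore assume that $\mu_v$ is a probability measure giving some set mass $1/3$. Let $\chi_v$ be the standardized indicator of this set. Then $\chi_v^2=1+\kappa\chi_v$ with $\kappa\ne0$. The products $\chi_A=\prod_{v\in A}\chi_v$ are orthonormal, and we consider densities near $1$ in their span.

*A constraint for each constrained set.* Let $C$ be constrained in $\mathcal G$, with last vertex $v$. Start with $Q_V=p$ and apply (5) along the peeling for $C$, ending at $R$. Put

$$F_C(p)=\int Q_R\,\chi_C\,d\mu.$$

This is a smooth function of $p$. It vanishes on the model, because there $Q_R=q_R$ and $C\not\subseteq\operatorname{fam}(R)$.

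At $p=1$ all the kernels equal $1$. Integrating out a vertex outside $C$ preserves the coefficient of $\chi_C$. A district step divides by a function free of $x_v$, so it preserves that coefficient to first order. Hence the differential at $p=1$ satisfies

$$dF_C(f)=\int f\chi_C\,d\mu.\tag{6}$$

*Distributions in the model.* For parameterizing $A$, put $f_A^R=\chi_A$ if $S(A)\subseteq R$, and $f_A^R=0$ otherwise. If $h$ is sterile in $R\supseteq S(A)$, then either $h\in H(A)\subseteq A$ or $h\notin\operatorname{fam}(S(A))$. Thus $\int f_A^R\,d\mu_h=f_A^{R-h}$ whenever $h$ is sterile in $R$.

For small $s$, the functions $1+sf_A^R$ are therefore a kernel system for $1+s\chi_A$. By (6), $A$ cannot be constrained in a graph with the same model. So $\mathcal G$ and $\mathcal G'$ have the same parameterizing sets.

Now assume (3), with $s$ and $t$ small. If $B$ is attached, then $1+sf_A^R+tf_B^R$ is a kernel system, since at most one district of $R$ contributes a factor other than $1$. If $B$ is detached, then $(1+sf_A^R)(1+tf_B^R)$ is a kernel system, since at most one factor depends on any given sterile vertex.

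If $B$ were attached in one graph and detached in the other, $F_{A-u}$ would vanish on both $1+s\chi_A+t\chi_B$ and $(1+s\chi_A)(1+t\chi_B)$. Comparing mixed second derivatives at $s=t=0$ gives $dF_{A-u}(\chi_A\chi_B)=0$. But

$$\chi_A\chi_B=\chi_{A\setminus B}\prod_{w\in B}(1+\kappa\chi_w),$$

so (6) gives the nonzero value $\kappa^{|B|-1}$. ∎

## Appendix C. Transformations that preserve the model

If $\mathcal G$ is obtained from $\bar{\mathcal G}$ by deleting edges, each intrinsic set of $\bar{\mathcal G}$ is closed in $\mathcal G$. Proposition 1 then gives $\mathcal P^{\mathrm n}(\mathcal G)\subseteq\mathcal P^{\mathrm n}(\bar{\mathcal G})$.

The next two lemmas give cases of equality. They resemble rules known for hidden variable models (Evans, 2016; Ansanelli, Wolfe and Spekkens, 2025). In both proofs we start from a kernel system $\bar q$ for $\bar{\mathcal G}$. We then define functions satisfying (1) on a family of $\mathcal G$-connected sets that is stable under the rule generating the intrinsic sets.

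**Lemma C.1.** *Suppose that, in an ADMG $\bar{\mathcal G}$,*
$$Z\subseteq\operatorname{pa}(b)\cap\operatorname{sib}(b),\qquad \operatorname{pa}(Z)\subseteq\operatorname{pa}(b),\qquad \operatorname{sib}(Z)\subseteq\operatorname{sib}(b)\cup\{b\}.$$
*Then the graph $\mathcal G$ obtained by deleting all bidirected edges between $Z$ and $b$ has the same model.*

*Proof.* For intrinsic sets of $\bar{\mathcal G}$ not containing $b$, keep $q_S=\bar q_S$. Let $S$ be an intrinsic set containing $b$. It contains $Z$, by Lemma A.1. Let $S^b$ be the $\mathcal G$-district of $b$ in $S$, and put $Y=S\setminus S^b$.

Every sibling of $Z$ outside $Zb$ remains a sibling of $b$ in $\mathcal G$, so $Y\subseteq Z$. Thus $S=S^b\cup Z$ is determined by $S^b$. The set $Y$ is closed in $\bar{\mathcal G}$, being a union of districts of the closed set obtained from $S$ by deleting $b$ and its descendants within $S$. Define

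$$q_{S^b}=\bar q_S/\bar q_Y.$$

Since $\operatorname{fam}(Z)\subseteq\operatorname{pa}(b)$, this is a function of $x_{\operatorname{fam}(S^b)}$. For every $\bar{\mathcal G}$-closed $R$, the product of $q$ over the $\mathcal G$-districts of $R$ equals $\bar q_R$.

If $h$ is sterile in $S^b$, then $h\notin\operatorname{fam}(Z)$. So $h$ is sterile in $S$, and $\bar q_Y$ is free of $x_h$. Hence

$$\int q_{S^b}\,d\mu_h=\bar q_{S-h}/\bar q_Y=q_{S^b-h},$$

because the $\mathcal G$-districts of $S-h$ are those of $Y$ and those of $S^b-h$. ∎

**Lemma C.2.** *Suppose that an ADMG $\bar{\mathcal G}$ contains $a\to b$ and $a\leftrightarrow b$, with $\operatorname{pa}(a)\subseteq\operatorname{pa}(b)$ and $\operatorname{sib}(a)\subseteq\operatorname{sib}(b)\cup\{b\}$. Then the graph $\mathcal G$ obtained by deleting $a\to b$ has the same model.*

*Proof.* Every intrinsic set of $\bar{\mathcal G}$ that contains $b$ also contains $a$. So these sets have the same families in both graphs, and we keep all $q_S=\bar q_S$.

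The only vertex that can become sterile is $a$. This happens when $b$ is its only child in $S$. The set $S-a$ is then connected, and we define $q_{S-a}=\int\bar q_S\,d\mu_a$. This function involves only $\operatorname{fam}(S)-a$, which is the family of $S-a$ in $\mathcal G$.

Let $h$ be sterile in $S-a$. Since $\operatorname{pa}(a)\subseteq\operatorname{pa}(b)$, it is sterile in $S$. By Tonelli's theorem,

$$\int q_{S-a}\,d\mu_h=\int\bar q_{S-h}\,d\mu_a.$$

If $h=b$, then $a$ is sterile in $S-h$, and the right side is $q_{S-a-h}$. Otherwise, the only factor of $\bar q_{S-h}$ involving $x_a$ belongs to the district $D$ containing $a$ and $b$. Its integral is $q_{D-a}$, and again we obtain $q_{S-a-h}$. ∎

**Proof of Proposition 4.** Form $\bar{\mathcal G}$ by adding $a\to b$ whenever $a\in\operatorname{pa}(S(b))$, and $a\leftrightarrow b$ whenever $a,b\in S(ab)$.

By Lemma A.1, an addition of the first kind leaves the parent set of every intrinsic set unchanged. It also creates no cycle. An addition of the second kind leaves the districts of $V$ and of every $S-h$ unchanged. So the model is unchanged, and by Lemma 3(i) so are all $S(A)$ and $H(A)$.

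Write $z\Rightarrow b$ if $\bar{\mathcal G}$ contains both $z\to b$ and $z\leftrightarrow b$. In that case $z\in S(b)$, so $\operatorname{pa}(z)\subseteq\operatorname{pa}(b)$. Also $\operatorname{sib}(z)\subseteq\operatorname{sib}(b)\cup\{b\}$, since $\{x,z,b\}$ is a witness for $xb$ when $x\leftrightarrow z$ and $x\neq b$. In particular, $\Rightarrow$ is transitive.

Take the vertices $b$ in reverse topological order, and apply Lemma C.1 with $Z=\{z:z\Rightarrow b\}$. Its hypotheses still hold at each stage. Indeed, if $b\leftrightarrow x$ has already been deleted, then $b\Rightarrow x$, so every edge $z\leftrightarrow x$ with $z\in Z$ has been deleted too. The final graph is $\mathcal G^\dagger$.

A witness in $\mathcal G^\dagger$ is a witness in $\bar{\mathcal G}$, so $\mathcal G^\dagger$ is maximal. A connected set of $\mathcal G^\dagger$ whose only sterile vertex is $b$ lies in $S(b)$. Its other vertices are therefore parents of $b$, and not siblings of $b$. So the set is $\{b\}$, and $\mathcal G^\dagger$ is arid. ∎

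**Proof of Proposition 6.** Since $\operatorname{pa}(a)\subseteq\operatorname{pa}(b)$ in $\mathcal G_\leftrightarrow$, either graph is acyclic if the other is. Form $\bar{\mathcal G}$ from $\mathcal G_\to$ by adding $z\leftrightarrow b$ for all $z\in Z$.

Lemma C.1 takes $\bar{\mathcal G}$ to $\mathcal G_\to$. Lemma C.2, followed by Lemma C.1 with the set $Z-a$, takes it to $\mathcal G_\leftrightarrow$. So the models agree. By Lemma B.1 the parameterizing sets agree, and maximality is preserved.

Suppose that one graph is arid, while the other has a connected set $E$ with $|E|>1$ and only one sterile vertex. Then $a,b\in E$. Let $E'$ be the district of $b$ in $E-a$.

The second inclusion in (2) gives $E\setminus E'\subseteq Z$. The first shows that any vertex of $E'$ with a child in $E\setminus E'$ is a parent of $b$. So $E'$ has only one sterile vertex. As $E'$ avoids $a$, it induces the same subgraph in both graphs, and aridity gives $E'=\{b\}$.

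Thus $E\subseteq Zb$. This is impossible in $\mathcal G_\to$, where $b$ has no sibling in $Z$. It is also impossible in $\mathcal G_\leftrightarrow$, where $a$ and $b$ are both sterile in $Zb$. ∎

## Appendix D. Proof of the characterization

All graphs in Lemmas D.1–D.6 are MArGs. For a constrained set $C$, put

$$M(C)=\{u: Cu\text{ is parameterizing}\}.$$

This set is disjoint from $C$ and is the same in concordant graphs. By Lemma 3(iii), $u\in H(Cu)$ for every $u\in M(C)$.

**Lemma D.1.** *Concordant MArGs have the same adjacencies and unshielded colliders. If $u\in M(C)$ and $c\in C$, then $u\to c$ in one graph if and only if $u\to c$ in the other.*

*Proof.* The adjacent pairs are the parameterizing pairs, and for such a pair $u\to c$ means $u\notin H(uc)$. So the last claim is concordance with $B=uc$ and $A=Cu$.

If $u$ is an unshielded collider between $x$ and $y$, then $u$, together with its siblings among $x$ and $y$, is a witness for $\{x,u,y\}$. Hence $u\in M(xy)$, and the last claim applies to both edges. ∎

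**Lemma D.2.** *If $a_0\to\cdots\to a_k\to c$, with all $a_i\in M(C)$ and $c\in C$, then $a_0$ and $c$ are not siblings.*

*Proof.* The last vertex of $C$ is last in each $Ca_i$, so it belongs to each $S(Ca_i)$. If $a_0\leftrightarrow c$, the union of these sets and $\{c\}$ is connected. No $a_i$ is sterile in it, so it is a witness for $C$, a contradiction. ∎

**Lemma D.3.** *If $a\leftrightarrow b$ in a reduced graph, some parent or sibling $x\ne b$ of $S(ab)$ is either a child of $b$ or not adjacent to $b$.*

*Proof.* If $a'\ne a$ is a sibling of $b$ in $S(ab)$, then $S(a'b)\subseteq S(ab)$ by Lemma 3(ii). The inclusion is strict, as the heads differ. By induction, we may assume that $a$ is the only sibling of $b$ in $S=S(ab)$.

Suppose that every parent or sibling of $S$, other than $b$, is a parent or sibling of $b$. A parent of $S$ that is a sibling of $b$ lies in $S$, because adding it to $S$ gives a witness. It would then equal $a$, which is sterile. As $b$ is also sterile, $\operatorname{pa}(S)\subseteq\operatorname{pa}(b)$.

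Similarly, a sibling of $S$ that is a parent of $b$ lies in $S$. So $Z=S-b$ satisfies (2), and the graph is not reduced. ∎

The next lemma ties each bidirected edge of a reduced graph to a constraint.

**Lemma D.4.** *Let $a\leftrightarrow b$ in a reduced graph, where $b$ is not an ancestor of $a$. There is a constrained set $C$ such that:*

*(i) $a\in M(C)$, $S(ab)\subseteq S(Ca)$, and $\operatorname{fam}(S(Ca))\subseteq C\cup M(C)$;*

*(ii) either $b\in C$, or $b\in M(C)$ and $b\to c\leftrightarrow a$ for some $c\in C$;*

*(iii) every child of $a$ in $\operatorname{fam}(S(Ca))$ belongs to $C$.*

*Proof.* Take a longest directed path $b=c_0\to\cdots\to c_r$ consisting of siblings of $a$. Apply Lemma D.3 to $a\leftrightarrow c_r$, obtaining $x$.

Suppose that $c_r\to x$. If $x$ is a parent of $S(ac_r)$, it is an ancestor of $a$ or of $c_r$, and both are impossible. If $x$ is a sibling of $S(ac_r)$, then $S(ac_r)\cup\{x\}$ is a witness for $ax$. Hence $a\leftrightarrow x$, and the path can be extended. We conclude that $x$ is not adjacent to $c_r$.

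Define a constrained pair $C_0$ as follows.

- If some $c_j$ with $j\ge1$ is not adjacent to $b$, put $C_0=bc_j$. Then $\{a,b,c_j\}$ is a witness for $C_0a$.
- Otherwise put $C_0=c_rx$. A witness for $C_0a$ consists of $S(ac_r)$, all the $c_i$, and also $x$ if it is a sibling of $S(ac_r)$.

In both cases $S^*=S(C_0a)$ contains $a$ and $b$, and hence contains $S(ab)$ by Lemma 3(ii). Let $C$ be a maximal constrained set with $C_0\subseteq C\subseteq\operatorname{fam}(S^*)$. Lemma 3(ii) gives $S(Ca)=S^*$, and (i) follows from maximality.

If $b\notin C$, we are in the second case. Let $c_j$ be the first vertex of the path in $C$. Its predecessors lie in $M(C)$, and it is adjacent to $b$. By Lemma D.2 and acyclicity, $b\to c_j$. This proves (ii).

For (iii), let $a\to y$ with $y\in\operatorname{fam}(S^*)$. Since $a$ is sterile in $S^*$, we have $y\in\operatorname{pa}(S^*)$. So $y$ is a proper ancestor of a vertex of $C$. If $y\in M(C)$, both $S(Ca)$ and $S(Cy)$ contain the last vertex of $C$. Neither $a$ nor $y$ is sterile in their union, which is therefore a witness for $C$. Hence $y\in C$, by (i). ∎

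**Lemma D.5.** *If $\mathcal G$ is reduced and $\mathcal G'$ is concordant with it, every bidirected edge of $\mathcal G$ is bidirected in $\mathcal G'$.*

*Proof.* Suppose that $a\leftrightarrow b$ in $\mathcal G$ and $a\to b$ in $\mathcal G'$.

*Case 1: $b$ is not an ancestor of $a$ in $\mathcal G$.* Take $C$ from Lemma D.4. By Lemma D.1, $b\notin C$. So $b\in M(C)$, and $b\to c\leftrightarrow a$ in $\mathcal G$ for some $c\in C$.

In $\mathcal G'$, Lemma D.1 gives $b\to c$ and excludes $a\to c$. Acyclicity excludes $c\to a$. Thus $a\to b\to c$ and $a\leftrightarrow c$ in $\mathcal G'$, contradicting Lemma D.2.

*Case 2: $\mathcal G$ has a directed path from $b$ to $a$.* Let $y$ be the last interior vertex of this path that is not a sibling of $b$. It exists, because the first interior vertex is a child of $b$. The vertices after $y$, together with $b$, form a witness for $ab$. Hence $y\in\operatorname{pa}(S(ab))$, and $B=\{a,b,y\}$ is parameterizing with $H(B)=ab$.

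If $b$ and $y$ are not adjacent, then $a\in M(by)$, contradicting Lemma D.1. So $b\to y$ in $\mathcal G$. Apply Lemma D.4 with $a$ and $b$ exchanged. We obtain $C$ with $b\in M(C)$, $y\in C$ and $a\in C\cup M(C)$.

By Lemma D.1, $a\to b\to y$ in $\mathcal G'$. So $y\in S'(B)$ and $b\notin H'(B)$. This has two consequences:

- By concordance, $B\not\subseteq Cb$, so $a\in M(C)$.
- By Lemma 3(iii), $ay$ is parameterizing, so $a$ and $y$ are adjacent.

In $\mathcal G$ the vertex $y$ is an ancestor of $a$, so Lemma D.1 excludes $a\to y$ in $\mathcal G'$. Acyclicity excludes $y\to a$ there. Hence $a\leftrightarrow y$ in $\mathcal G'$, contradicting Lemma D.2. ∎

**Lemma D.6.** *Let $\mathcal G$ and $\mathcal G'$ be reduced and concordant. If $u\to w$ in $\mathcal G$ and $w\to u$ in $\mathcal G'$, then $\operatorname{sib}(u)=\operatorname{sib}(w)$.*

*Proof.* The bidirected edges agree by Lemma D.5. By symmetry, it suffices to rule out a vertex $x$ that is a sibling of $u$ but not of $w$.

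For such an $x$, the path $(x,u,w)$ has a collider at $u$ in $\mathcal G'$ but not in $\mathcal G$. By Lemma D.1, $x$ and $w$ are adjacent, and so are joined by a directed edge in each graph.

*Case 1: $w\to x$ in $\mathcal G$.* Apply Lemma D.4 in $\mathcal G$ with $(a,b)=(u,x)$. Then $u\in M(C)$, and $w\in C$ by part (iii). The reversal of $u\to w$ contradicts Lemma D.1.

*Case 2: $x\to w$ in both graphs.* Apply Lemma D.4 in $\mathcal G'$ with $(a,b)=(x,u)$. Then $x\in M(C)$, and $w\in C$ by part (iii). Lemma D.1 excludes $u\in M(C)$, so $u\in C$.

Thus $B=\{x,u,w\}\subseteq Cx$. In $\mathcal G$ we have $H(B)=\{w\}$, whereas $H'(B)=H'(xu)=xu$. This contradicts concordance.

*Case 3: $x\to w$ in $\mathcal G$ and $w\to x$ in $\mathcal G'$.* The roles of $u$ and $x$ are now symmetric, so assume that $x$ is not an ancestor of $u$ in $\mathcal G'$. Apply Lemma D.4 in $\mathcal G'$ with $(a,b)=(u,x)$.

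Both $w$ and $x$ lie in $C\cup M(C)$, and $u\in M(C)$. Applying Lemma D.1 to the two reversed edges gives first $w\in M(C)$ and then $x\in M(C)$. So $x\to c\leftrightarrow u$ in $\mathcal G'$ for some $c\in C$.

The path $(w,u,c)$ has a collider at $u$ in $\mathcal G'$ but not in $\mathcal G$, so $w$ and $c$ are adjacent. As $w\to x\to c$ in $\mathcal G'$, Lemma D.2 and acyclicity give $w\to c$ there. By Lemma D.1, $w\to c$ in $\mathcal G$ too. Now $u\to w\to c$ and $u\leftrightarrow c$ in $\mathcal G$, contradicting Lemma D.2. ∎

**Proof of Theorem 8.** Lemma B.1 shows that (i) implies (ii). Propositions 4 and 6 show that (iv) implies (i).

*(ii) implies (iii).* Each graph has the same model as its reduced form, and so is concordant with it. The two reduced forms are therefore concordant. Lemmas D.5 and D.6 give (a) and (c), and the directed parts have the same adjacencies.

Let $u\to w\leftarrow x$ be an unshielded collider of one directed part. If $u$ and $x$ are not adjacent in the mixed graph, Lemma D.1 preserves it. If $u\leftrightarrow x$, then neither $u$ nor $x$ has the same siblings as $w$, and (c) preserves it. This proves (b).

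*(iii) implies (iv).* We use Theorem 2 of Chickering (1995). It states that one DAG can be turned into any Markov equivalent DAG by reversing, once each, the edges on which they differ, so that each edge $a\to b$ satisfies $\operatorname{pa}(b)=\operatorname{pa}(a)\cup\{a\}$ when it is reversed.

Apply this to the directed parts. By (c), each reversed edge also has $\operatorname{sib}(a)=\operatorname{sib}(b)$. So $a\to b$ can be changed to $a\leftrightarrow b$ and then to $b\to a$ by covered mark changes, with $Z=\{a\}$ and $Z=\{b\}$. All intermediate graphs are MArGs by Proposition 6.

*Running time.* Let $n=|V|$. Peeling takes $O(n^3)$ time, so $\mathcal G^\dagger$ can be computed in $O(n^5)$. Reduction makes at most $n^2$ changes. Each is found by testing (2) for $O(n^2)$ ordered pairs, at a cost of $O(n^2)$ per pair. Checking (a)–(c) takes $O(n^3)$. ∎

## Appendix E. Results on Gaussian models

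We have $\mathcal L(\mathcal G)\subseteq\mathcal N(\mathcal G)$: take $q_R$ to be the $N(0,\Omega_{RR})$ density evaluated at $((I-\Lambda)x)_R$.

The operations (5) map nondegenerate Gaussian kernels to nondegenerate Gaussian kernels. Their coefficients are rational functions of the covariance matrix, with no poles on the positive definite cone. By Proposition 1, $\mathcal N(\mathcal G)$ is the common zero set of finitely many such functions. Hence algebraically equivalent graphs satisfy

$$\mathcal L(\mathcal G)\subseteq\mathcal N(\mathcal G'),\qquad \mathcal L(\mathcal G')\subseteq\mathcal N(\mathcal G).\tag{7}$$

We shall deduce concordance from (7), using covariance matrices that become singular.

**Lemma E.1.** *Let $k_1,\dots,k_r\in\mathbb R^V$ be vectors whose supports have pairwise disjoint witnesses $E_1,\dots,E_r$ in $\mathcal G$. There are matrices $K(t)$ with $K(t)^{-1}\in\mathcal L(\mathcal G)$ such that, as $t\to\infty$,*
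$$K(t)=tQ+O(1),\qquad \det K(t)\asymp t^r,$$
*where $Q$ is positive semidefinite of rank $r$ and its range is spanned by the $k_i$.*

*Proof.* Choose $\xi_i$ with support exactly $E_i$ and equal to $k_i$ on $\operatorname{st}(E_i)$. For each $w\in\operatorname{pa}(E_i)$, choose one child $c\in E_i$ and put

$$\Lambda_{cw}=\frac{\xi_i(w)-k_i(w)}{\xi_i(c)}.$$

Set the other entries of $\Lambda$ to zero. Since the witnesses are disjoint, $(I-\Lambda)^{\mathsf T}\xi_i=k_i$ for every $i$.

Let $\Omega_0$ be the matrix of the quadratic form

$$\sum_i\ \sum_{\substack{v\leftrightarrow w\\ v,w\in E_i}}\Big(\frac{y_v}{\xi_i(v)}-\frac{y_w}{\xi_i(w)}\Big)^2+\sum_{v\notin\bigcup_iE_i}y_v^2.$$

Its null space is spanned by the $\xi_i$. Take $K(t)=(I-\Lambda)^{\mathsf T}(\Omega_0+I/t)^{-1}(I-\Lambda)$. ∎

In the next three lemmas, all graphical terms refer to one graph, and $K(t)^{-1}$ is a family in its Gaussian nested model. For closed $R$, write

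$$q_R\propto\exp(-x^{\mathsf T}K_Rx/2),\qquad d_R=\det (K_R)_{RR},\qquad d_\emptyset=1.$$

The matrix $K_R$ is supported on $\operatorname{fam}(R)$. Over the districts of $R$, the matrices add and the $d$'s multiply, the latter because $q_R(0)=(2\pi)^{-|R|/2}d_R^{1/2}$. For sterile $h$, Gaussian integration gives

$$K_{R-h}=K_R-\frac{K_Re_he_h^{\mathsf T}K_R}{(K_R)_{hh}},\qquad d_R=(K_R)_{hh}\,d_{R-h}.\tag{8}$$

In particular $0\preceq K_{R-h}\preceq K_R$.

Say that $R$ *carries* a positive semidefinite matrix $Q$ of rank $r$ if $K_R=tQ+O(1)$ and $d_R\ge ct^r$ for some $c>0$ and all large $t$.

**Lemma E.2.** *Suppose that $R$ carries $Q$.*

*(i) If $h\in\operatorname{st}(R)$ and $Q_{hh}=0$, then $R-h$ carries $Q$.*

*(ii) If $h\in\operatorname{st}(R)$ and $Q_{hh}>0$, then $R-h$ carries a matrix with range $\{y\in\operatorname{range}Q:y_h=0\}$.*

*(iii) If $D$ is a district of $R$ and $K_{R\setminus D}=O(1)$, then $D$ carries $Q$.*

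*Proof.* Part (ii) follows from (8), the new matrix being the Schur complement of $Q$ at $h$. Part (iii) follows because $d_{R\setminus D}=O(1)$.

For (i), we have $K_Re_h=O(1)$. Also $d_{R-h}=O(t^r)$, since $K_{R-h}\preceq K_R$. Thus $(K_R)_{hh}=d_R/d_{R-h}$ is bounded away from zero, as well as bounded above. Now apply (8). ∎

**Lemma E.3.** *Suppose that $R$ carries $kk^{\mathsf T}$, where $k\neq0$ has support $A$. Then $A$ is parameterizing and $S(A)\subseteq R$. Moreover, $K_{R\setminus D}=O(1)$ for the district $D$ of $R$ containing $S(A)$.*

*Proof.* We shrink the current set $T$, starting from $R$, so that it always carries $kk^{\mathsf T}$. Sterile vertices outside $A$ can be deleted, by Lemma E.2(i).

If there are none, choose $v\in\operatorname{st}(T)\subseteq A$, and let $T_v$ be its district in $T$. By Lemma E.2(ii), $K_{T-v}=O(1)$. Since $T\setminus T_v$ is a union of districts of $T-v$, Lemma E.2(iii) lets us replace $T$ by $T_v$.

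We end with an intrinsic set $T$ such that $\operatorname{st}(T)\subseteq A$. Also $A\subseteq\operatorname{fam}(T)$, because $T$ carries $kk^{\mathsf T}$. So $T=S(A)$.

No step increases $K_{T\cap D}$ in the semidefinite order, so $K_D\succeq K_{S(A)}$. Hence $0\preceq K_{R\setminus D}\preceq K_R-K_{S(A)}=O(1)$. ∎

**Lemma E.4.** *Suppose that $V$ carries $Q$ of rank two, and that the support $A$ of its range is parameterizing. For $w\in A$, let $A_w$ be the support of a nonzero vector in this range that vanishes at $w$. Assume that $A_u=A-u$ is constrained for some $u\in A$.*

*Then, for the last vertex $v$ of $A$, the set $A_v$ is parameterizing and $S(A_v)\cap S(A)=\emptyset$.*

*Proof.* Follow the peeling for $A$. Vertex deletions preserve the property of carrying $Q$.

Consider a stage at which $R$ carries $Q$ and $\operatorname{st}(R)\subseteq A$. Then $v$ is sterile, and $R-v$ carries a rank one matrix whose range has support $A_v$. By Lemma E.3, $A_v$ is parameterizing and $S(A_v)\subseteq R-v$.

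Suppose that $S(A_v)$ meets $S(A)$. At each such stage it then lies in the district $D$ of $v$ in $R$. Lemma E.3, applied to $R-v$, gives $K_{R\setminus D}=O(1)$, so $D$ carries $Q$.

By induction, $S(A)$ carries $Q$. The vertex $u$ is sterile in $S(A)$. Deleting it and applying Lemma E.3 shows that $A_u$ is parameterizing, a contradiction. ∎

**Proof of Theorem 10.** Assume (7). Lemma E.1 with $r=1$ and Lemma E.3 show that the two graphs have the same parameterizing sets.

Suppose that they are not concordant. Choose a triple as in (3) on which they disagree, with $|A|$ as large as possible. Say that $B$ is detached in $\mathcal G$ and attached in $\mathcal G'$. Let $v$ and $v'$ be the last vertices of $A$ in $\mathcal G$ and $\mathcal G'$, respectively. By Lemma 3(i), a detached set cannot contain the last vertex of $A$. So $v\notin B$.

*Step 1.* We claim that $v'\in B-u$, and that

$$A\setminus B_0\text{ is parameterizing and detached in }\mathcal G'\quad\text{whenever }v'\in B_0\subseteq B-u.\tag{9}$$

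For any $B_0\subseteq B-u$, let $k_1$ be the indicator vector of $B$. Let $k_2$ equal $1$ on $B_0$, $2$ at $u$, $3$ on the rest of $A$, and $0$ elsewhere. Their supports $B$ and $A$ have disjoint witnesses in $\mathcal G$. By Lemma E.1 and (7), Lemma E.4 applies in $\mathcal G'$ to their span. Here

$$A_u=A-u,\qquad A_w=B\ \ (w\in A\setminus B),\qquad A_w=A\setminus B_0\ \ (w\in B_0).$$

Since $A-u$ is constrained and $B$ is attached in $\mathcal G'$, that lemma forces $v'\in B-u$. It then gives (9).

*Step 2.* In particular, $A-v'$ is detached in $\mathcal G'$. It is attached in $\mathcal G$, as it contains $v$. Apply Step 1 to this set, with the graphs exchanged. We find that

$$B^*\text{ is parameterizing and detached in }\mathcal G\quad\text{whenever }\{u,v'\}\subseteq B^*\subseteq A-v.\tag{10}$$

Also $u\notin H'(A-v')$, so $A-v'-u$ is parameterizing. Its witnesses in $\mathcal G$ contain $v$. If $v'\to v$ in $\mathcal G$, they would be witnesses for $A-u$. So this edge is absent.

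*Step 3.* We now work in $\mathcal G$. By (10), $u\notin S(uv')$. Hence $v'$ comes after $u$, lies in $S(uv')$, and does not lie in $S(A)$. Thus $v'\in\operatorname{pa}(S(A))$.

Follow a directed path from $v'$ through $S(A)$ until it first returns to $A$, at a vertex $x$. This must happen, since $H(A)\subseteq A$. If $x\ne v$, then $B^*=\{u,v',x\}$ has last vertex $x\in S(A)$, contradicting (10). So $x=v$. By Step 2, the vertex $y$ preceding $v$ on the path is not $v'$. Thus $y\in S(A)\setminus A$.

The set $Ay$ is parameterizing. The set $Ay-u$ is constrained: any witness would contain its last vertex $v$, and since $y\to v$ it would also be a witness for $A-u$. So $(u,B,Ay)$ satisfies (3). The graphs still disagree on whether $u$ lies in the head of $B$, which contradicts the choice of $A$.

The graphs are therefore concordant, and Theorem 8 gives the first assertion. For the remaining ones, (i) implies (ii) by Theorem 8 with real state spaces. Next, (ii) implies (iii) because $\mathcal N(\mathcal G)=\mathcal L(\mathcal G^\dagger)$. Finally, (iii) implies (i) by the first assertion and Proposition 4. ∎

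## Appendix F. Results on invariant marks

**Proof of Theorem 11.** Reduction only removes arrowheads, which proves (i).

For (ii), suppose that $a\to b$ is loose in a member of $\mathcal C$, with set $Z$. Let $z$ be the last vertex of $Z$. Replacing $z\to b$ by $z\leftrightarrow b$ is a covered mark change, after which $Z-z$ satisfies (4). Repeating this, we reach a member containing $a\leftrightarrow b$.

Conversely, suppose that $a\to b$ occurs in every reduced member but not in some member. That member contains $a\leftrightarrow b$. When this edge becomes $a\to b$ during reduction, it is loose, by (2).

It remains to show that looseness survives a later covered change of $u\leftrightarrow v$ to $u\to v$, made with a set $Y$. Condition (4) can be affected in only three ways.

- *$v\in Z$ and $u\notin\operatorname{pa}(b)$.* Then (4) gives $u\leftrightarrow b$, so (2) gives $b\in Y\cup\operatorname{sib}(v)\cup\{v\}$. This is impossible, as $v\to b$ and $Y-u\subseteq\operatorname{pa}(v)$.
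- *$u=b$ and $v\in\operatorname{sib}(Z)$.* This is impossible, as $Z\subseteq\operatorname{pa}(b)\subseteq\operatorname{pa}(v)$.
- *$v=b$.* Then $Z\cup Y$ satisfies (4) after the change.

This proves (ii).

For the computation, fix a reduced member. Any graph related to it by (a)–(c) lies in $\mathcal C$, by the proof of Theorem 8, and is reduced by Lemma D.5. Condition (c) has the form found in interventional Markov equivalence (Hauser and Bühlmann, 2012), and we encode it with auxiliary vertices.

For each $x\in V$, add to the directed part a vertex $x^*$ with two new parents and with children $\operatorname{sib}(x)$. In the Markov equivalence class of the enlarged DAG, all the new edges keep their orientation. An original edge whose endpoints have different siblings forms an unshielded collider with some $x^*$. Hence the DAGs in this class correspond exactly to the reduced members of $\mathcal C$.

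The algorithm of Meek (1995) decides, in polynomial time, whether a Markov equivalence class of DAGs has a member with prescribed edge orientations. This finds the directed edges common to all reduced members.

Let $a\to b$ be such an edge. In a given reduced member, (4) holds for some set if and only if it holds for the district $Z$ of $a$ in $\operatorname{pa}(b)$. A parent of $b$ whose edge can be reversed has the same siblings as $b$, and so has no sibling in $\operatorname{pa}(b)$. Therefore $Z$ is the same in all reduced members, as is the truth of the second inclusion in (4).

By acyclicity, the first inclusion says that no vertex outside $\operatorname{pa}(b)\cup\operatorname{ch}(b)\cup\{b\}$ is a parent of $Z$, where $\operatorname{ch}(b)$ is the set of children of $b$. This union is also the same in all reduced members. The inclusion thus prescribes the orientations of a fixed set of edges, and one more application of Meek's algorithm decides whether it can hold. ∎
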